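# A Hasse–Arf theorem for Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a local field of characteristic $p$. To a Langlands parameter for a split reductive group over $F$ we attach a number $\delta$, which corrects its depth at the torsion primes. We prove, for all groups and all $p$, that the denominator of $\delta$ divides a fundamental degree of the Weyl group. For all irreducible representations of $\mathrm{SL}_n(F)$, and for the simple cuspidal representations of all split simple groups, $\delta$ is the Moy–Prasad depth.

Bushnell and Henniart [6] determined the Langlands parameter $\sigma$ of an epipelagic representation $\pi$ of $\mathrm{GL}_n(F)$. When $n$ is a power of $p$, their answer contains an anomaly. The components of $\pi$ on $\mathrm{SL}_n(F)$ have depth $1/n$, in the sense of Moy and Prasad [18]. Their parameter is the projective representation defined by $\sigma$, and by [6] 5.3 Theorem it has depth $1/(n+1)$.

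This is not peculiar to $\mathrm{SL}_n$. For a representation of a split group, the denominator of the depth divides a fundamental degree of the Weyl group [20]. The same holds for the slope of a formal connection in characteristic zero [7]. For wildly ramified parameters it is false: as Xu and Yi observe in [25], when $p=2$ the Bessel isocrystal has slope $1/(2n+1)$ in $\mathrm{SO}_{2n+1}$ and slope $1/7$ in $G_2$. So the last ramification jump cannot be the Galois counterpart of depth. We propose a replacement and prove the missing integrality theorem for it.

**1.** Let $\mathcal I$ be the inertia group of $F$, with upper ramification subgroups $\mathcal I^r$, and put $\Gamma_r=\mathcal I/\mathcal I^r$ for $r>0$. Let $\hat G$ be a connected complex reductive group with flag variety $B$. Let $\varphi:\mathcal I\to\hat G$ be a homomorphism with open kernel. Its *depth* $d(\varphi)$ is the infimum of the $r$ for which $\varphi$ factors through $\Gamma_r$.

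For $r>d(\varphi)$, the group $\Gamma_r$ acts on $B$. Say that $\varphi$ is *$r$-split* if the map to equivariant cohomology
$$H^*(\Gamma_r,\mathbb F_p)\longrightarrow H^*_{\Gamma_r}(B,\mathbb F_p)$$
is injective. Define
$$\delta(\varphi)=\inf\{r:\ \varphi\text{ is $r$-split}\}.$$
Then $\delta(\varphi)\ge d(\varphi)$. Equality holds if $p$ is not a torsion prime of $\hat G$, or if wild inertia maps into a torus.

**2.** Suppose that $F$ has characteristic $p$. The $p$-exceptional degrees in the next statement are those of Kac [14], recalled in 1.2.

**Theorem A.** *For every $\hat G$, every $p$ and every $\varphi$, there is a fundamental degree $D$ of $\hat G$ such that $D\,\delta(\varphi)\in\mathbb Z$. If $\delta(\varphi)>d(\varphi)$, then $\delta(\varphi)$ is not an integer and its denominator divides a $p$-exceptional degree.*

For $\hat G=\mathrm{GL}_1$, this is the Hasse–Arf theorem.

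**Theorem B.** *If $\pi$ is an irreducible smooth representation of $\mathrm{SL}_n(F)$ with parameter $\varphi$, then the depth of $\pi$ is $\delta(\varphi)$.*

**Theorem C.** *Let $\hat G$ be almost simple, with Coxeter number $h$. Every wildly ramified $\varphi$ has $\delta(\varphi)\ge1/h$, with equality if and only if $d(\varphi)\le 1/h$.*

Equality holds for the parameters attached in [12], [26] to the simple cuspidal representations of Gross and Reeder [11], and those representations have depth $1/h$. So $\delta$ removes the anomaly for all simple groups, including $E_8$ at $p=2,3,5$.

**3.** We conjecture that $\delta(\varphi)$ is the depth of the corresponding representations for every split group. We do not prove this in general. Our results for $p$-adic fields are also partial. If $F$ has absolute ramification index $e_F$, then Theorem C holds unchanged, while Theorems A and B hold when $\delta(\varphi)$, respectively the depth of $\pi$, is less than $pe_F/(p-1)$.

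The failure of depth preservation for $\mathrm{SL}_n$ was studied in [3]. Depth preservation in tame situations is treated in [8]. The revised depth of [17] addresses a different failure, caused by wildly ramified tori.

**4.** The proof has three steps. In §2 we express the cohomology of $\Gamma_r$ through functions on small polydiscs around the diagonal. In §3 we attach to a class a leading term, which lies in the cohomology of the additive group and obeys an integrality constraint. In §4 we specialize equivariant cohomology at $r=\delta(\varphi)$. This gives a deformation of $H^*(B)$ over a polynomial ring whose variable has degree equal to the denominator of $r$. If that denominator divides no fundamental degree, the deformation has a section, and we derive a contradiction.

Several ideas are borrowed. The polydiscs come from the geometric treatment of ramification in [9], [1], and the vanishing argument of 2.4 is modelled on Tate [23]. Relations in groups like $\Gamma_r$ were studied in [10], [2]. The notion of splitting imitates the generically split flag varieties of [19], and 3.3 adapts a familiar property of Miller's algebra [16].

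## 1. Preliminaries and notation

**1.1.** Until the end of §4, except in 1.4, we take $F=k((t))$ with $k$ algebraically closed of characteristic $p$, and $\mathcal I$ is the absolute Galois group of $F$. The inertia group of any local field of characteristic $p$ has this form. Cohomology of groups and spaces has coefficients in $\mathbb F_p$.

For a finite Galois extension $L/F$, let $d(L)$ be its largest upper jump, with $d(L)=0$ if it is tame. Let $\psi_L$ be its inverse Herbrand function [21]. The group $\mathcal I^r$ fixes $L$ if and only if $d(L)<r$. By definition, $H^*_{\Gamma_r}(B)$ is the direct limit of the groups $H^*_{\mathrm{Gal}(L/F)}(B)$, where $d(L)<r$ and $\varphi$ factors through $\mathrm{Gal}(L/F)$. So any class in it comes from some $\Gamma_s$ with $s<r$.

**1.2.** The fundamental degrees $d_1,\dots,d_\ell$ are those of the Weyl group acting on the Lie algebra of a maximal torus of $\hat G$. A basis of the characters of this torus gives Chern classes $\tau_1,\dots,\tau_\ell$ in $R=H^*(B)$. They lift to equivariant cohomology.

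By Kac [14] (see also [19] §4), the relations among the $\tau_j$ are generated by a regular sequence, $R$ is free over the subring that the $\tau_j$ generate, and $R/(\tau)$ is a truncated polynomial algebra. Thus
$$R=\mathbb F_p[\tau_1,\dots,\tau_\ell,u_1,\dots,u_\nu]\big/\big(f_1,\dots,f_\ell,\ u_1^{p^{e_1}}-g_1,\dots,u_\nu^{p^{e_\nu}}-g_\nu\big).\tag{1.2.1}$$
The relations are homogeneous, $f_j\in\mathbb F_p[\tau]$, $g_i\in(\tau)$ and $e_i\ge1$. In this presentation we count half the cohomological degree. If $u_i$ has degree $a_i$, the numbers $D_i=a_ip^{e_i}$ are the *$p$-exceptional degrees*. One has $\nu=0$ unless $p$ is a torsion prime of $\hat G$.

**Lemma.** *The degree of each relation in (1.2.1) divides a fundamental degree.*

*Proof.* The presentation is a complete intersection, and $R$ has Poincaré polynomial $\prod_j(1-T^{d_j})/(1-T)$. So the list of relation degrees coincides with the list formed by the $d_j$ and the $a_i$. A relation degree that is maximal for divisibility is not an $a_i$, since $a_i$ properly divides $D_i$. It is therefore some $d_j$. ∎

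**1.3.** Let $r>d(\varphi)$. Say that a class in $H^*(B)$ *lifts* if it comes from $H^*_{\Gamma_r}(B)$.

**Lemma.**
1. *Suppose all classes of degree less than $q$ lift. There is then a linear map $H^q(B)\to H^{q+1}(\Gamma_r)$, compatible with inflation, whose kernel consists of the classes that lift and whose image vanishes in $H^*_{\Gamma_r}(B)$.*
2. *The parameter $\varphi$ is $r$-split if and only if every class in $H^*(B)$ lifts.*

*Proof.* As $\hat G$ is connected, the Serre spectral sequence has $E_2=H^*(\Gamma_r)\otimes H^*(B)$. In (1), the rows below the $q$-th consist of permanent cycles. So the first non-zero differential on $E^{0,q}$, if there is one, is a map
$$d_n:H^q(B)\to H^n(\Gamma_r)\otimes H^{q-n+1}(B).$$
For a simple root $\alpha$, integrate along the corresponding equivariant $\mathbb P^1$-fibration of $B$ and pull back. This gives an endomorphism of the spectral sequence, lowering the row by $2$. On $H^*(B)$ it is the divided difference operator $\Delta_\alpha$. Since $\Delta_\alpha b$ lifts for $b\in H^q(B)$, we get $(1\otimes\Delta_\alpha)d_nb=0$. The action on Schubert classes [4] shows that the common kernel of the $\Delta_\alpha$ is $H^0(B)$. Hence $n=q+1$, and $d_{q+1}$ is the required map.

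In (2), one implication follows from (1) and the other from the Leray–Hirsch theorem. ∎

It follows, with 1.1, that $\varphi$ is $r$-split precisely when $r>\delta(\varphi)$. If $\nu=0$, all classes lift, so $\delta(\varphi)=d(\varphi)$. The same equality holds if wild inertia maps into a torus. Indeed, the Sylow pro-$p$ subgroup of $\Gamma_r$ then fixes a point of $B$, and restriction to that subgroup is injective on cohomology. In particular, $\delta(\varphi)=0$ when $\varphi$ is tame.

**1.4.** Let $F$ be $p$-adic, with prime element $\varpi$, and put $c_F=pe_F/(p-1)>1$. The extension $F(\varpi^{1/p^\infty})/F$ is arithmetically profinite, with first jump $c_F$. Its field of norms [24] is a local field of characteristic $p$ having the same groups $\Gamma_r$, compatibly, for all $r\le c_F$. Statements involving only those groups therefore transfer to $F$. This gives the $p$-adic assertions of the introduction.

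## 2. Cohomology of ramification quotients

**2.1.** For a real number $r>0$, let $A^n_r$ be the ring of series
$$f=\sum_{\gamma\in\mathbb Z,\ I\in\mathbb N^n}c_{\gamma,I}\,t^{-\gamma}z^I,\qquad c_{\gamma,I}\in k,$$
for which
$$v_r(f)=\inf\{r|I|-\gamma:\ c_{\gamma,I}\ne0\}$$
is not $-\infty$. These are the bounded functions on the open polydisc $v(z_i)>r$ over $F$.

Regard $f$ as a function of $(t_0,\dots,t_n)$, where $t_0=t$ and $t_i=t_{i-1}(1+z_i)$. Omitting and repeating variables makes $A_r$ a cosimplicial commutative ring. Write $\partial$ for its differential and $\Phi$ for the Frobenius $f\mapsto f^p$. We use the cosimplicial subrings
$$A^+_r=\{f:v_r(f)\ge0\},\qquad A^\dagger_r=\bigcup_{s<r}A_s .$$
An element of $A_r^\dagger$ has only finitely many terms with $r|I|\le\gamma$.

We call $\gamma$ the *weight*. The series of weight $\gamma$ form a subcomplex $C_\gamma$, with $C_\gamma^n=t^{-\gamma}k[[z_1,\dots,z_n]]$.

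**2.2.** Let $L=k((t'))$ be a finite Galois extension of $F$, with group $G$. Let $A_r(L)$ be the ring of 2.1 formed with $L$ and the radius $\psi_L(r)$. Define $A_r^+(L)$ and $A_r^\dagger(L)$ likewise.

**Lemma.** *If $r\ge d(L)$, then $A^n_r(L)=L\otimes_FA_r^n$, and the valuations agree up to the factor $|G|$. If $r>d(L)$, then $z_i$ equals $b_1z_i'$ plus terms of strictly greater valuation, for some $b_1\in L^\times$.*

*Proof.* Using the coordinates $t_i/t_0-1$, we reduce to $n=1$. Put $z_g=g(t')/t'-1$ for $g\in G$. Weierstrass preparation gives
$$z=\epsilon\prod_{g\in G}(z'-z_g)=\sum_{j\ge1}b_jz'^j,\qquad \epsilon\in\mathfrak o_L[[z']]^\times .$$
For $g\ne1$, we have $v_L(z_g)\le\psi_L(d(L))$. So the linear term dominates at radius $\psi_L(r)$, and does so strictly if $r>d(L)$. By [21] IV §3, its valuation there is
$$\sum_{g\in G}\min\{v_L(z_g),\psi_L(r)\}=|G|\,r.$$
Substitution is therefore an isomorphism of the rings of bounded functions. ∎

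Let $r\ge d(L)$, and let $X$ be a $G$-space with singular cochains $C(X)$. Put
$$A_r(X)=\big(C(X)\otimes_{\mathbb F_p}A_r(L)\big)^G,$$
with the diagonal cosimplicial structure. By Galois descent, this is unchanged if $L$ is enlarged subject to $d(L)\le r$. By the normal basis theorem, $M\otimes A_r^n(L)$ is $G$-acyclic for every $\mathbb F_p[G]$-module $M$. So the second of the maps
$$C(G,C(X))\longrightarrow C\big(G,C(X)\otimes A_r(L)\big)\longleftarrow A_r(X)$$
is a quasi-isomorphism. We obtain a ring homomorphism
$$H^*_G(X)\longrightarrow H^*(A_r(X)).\tag{2.2.1}$$
The same applies to $A^\dagger_r$ when $r>d(L)$.

**2.3.** We put $C_\gamma$ in normal form. Filter it by degree in $z$. The graded complex is the standard cochain complex of the additive group, with cohomology
$$S=\textstyle\bigwedge(x_0,x_1,\dots)\otimes k[y_0,y_1,\dots]$$
for odd $p$ ([13] I.4). Here $x_n\in H^1$ is the class of $z^{p^n}$, and $y_n\in H^2$ is the class of the $p^n$-th power of $((z_1+z_2)^p-z_1^p-z_2^p)/p$. For $p=2$, we have $S=k[x_0,x_1,\dots]$ and $y_n=x_n^2$. In both cases, $S$ has a basis of monomials
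$$\mu=\prod_n x_n^{\epsilon_n}y_n^{j_n},\qquad \epsilon_n\in\{0,1\},\quad j_n\ge0.$$
The degree of $\mu$ in $z$ is $|\mu|=\sum_n(\epsilon_np^n+j_np^{n+1})$.

Consider a pair $\beta=(\gamma,\mu)\neq(0,1)$. Its *level* $\lambda$ is the least of $v_p(\gamma)$ and the indices occurring in $\mu$. We call $\beta$ a *source*, and define a monomial $\mu'$, in the following two cases.

- (a) $v_p(\gamma)=\lambda$ and $\epsilon_\lambda=0$. Here $\mu'=x_\lambda\mu$, so $|\mu'|-|\mu|=p^\lambda$.
- (b) $v_p(\gamma)>\lambda$ and $\epsilon_\lambda=1$. Here $\mu'$ is obtained by replacing the factor $x_\lambda$ with $y_\lambda$, so $|\mu'|-|\mu|=(p-1)p^\lambda$.

The remaining pairs are *targets*. The map $(\gamma,\mu)\mapsto(\gamma,\mu')$ is a level-preserving bijection from sources to targets.

Put $X_0=\sum_{i=1}^{p-1}(-1)^{i-1}z^i/i$ and $X_n=\Phi^nX_0$. Since $X_0$ is a truncated logarithm, the leading form of $Y_n=\partial X_n$ represents $\pm y_n$. For a source $\beta=(\gamma,\mu)$, let $e_\beta$ be the cup product of $t^{-\gamma}$ and the cochains $X_n^{\epsilon_n}Y_n^{j_n}$, in increasing order of $n$.

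Write $\mu[N]$ for $\mu$ with all indices increased by $N$. Then $\Phi e_\beta=e_{\Phi\beta}$, where $\Phi\beta=(p\gamma,\mu[1])$. Every source is uniquely of the form $\Phi^N\beta$ with $\beta$ of level $0$.

**Lemma.** *The leading forms of $e_\beta$ and $\partial e_\beta$ represent non-zero multiples of $\mu$ and $\mu'$. Let $W_\gamma$ be the closed span of these cochains in weight $\gamma$, together with $1$ if $\gamma=0$. Then $W_\gamma$ is a deformation retract of $C_\gamma$, by maps that do not lower the degree in $z$.*

*Proof.* Apply the Leibniz rule to $e_\beta$. Differentiating $t^{-\gamma}$ introduces the factor $(1+z)^{-\gamma}-1$. For $\gamma\ne0$, its leading form is a non-zero multiple of $x_{v_p(\gamma)}$. Differentiating $X_n$ raises the degree by $(p-1)p^n$. In each of the cases (a) and (b), exactly one term gives the least increase, and that term yields $\mu'$.

So $\mathrm{gr}\,W_\gamma\to\mathrm{gr}\,C_\gamma$ is an injective quasi-isomorphism. The complete filtered complex $C_\gamma/W_\gamma$ has acyclic graded pieces. It is therefore contractible as a filtered complex, and it splits off. ∎

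We apply the lemma in all weights at once. The cohomology of $A_r$, $A_r^+$ or $A_r^\dagger$ may then be computed with those series
$$a+\sum_\beta(a_\beta e_\beta+c_\beta\,\partial e_\beta)\tag{2.3.1}$$
that lie in the complex concerned. The valuation of such a series is the infimum of the valuations of its terms, and
$$v_r(e_\beta)=r|\mu|-\gamma,\qquad v_r(\partial e_\beta)=r|\mu'|-\gamma .$$

**2.4.** For $i\ge1$, let $\mathcal B^i_r$ be the set of sources $(\gamma,\mu)$ of level $0$ such that $\mu$ has cohomological degree $i-1$ and
$$r|\mu|\le\gamma<r|\mu'| .$$

**Proposition.** *For $i\ge1$, there is an isomorphism of abelian groups $H^i(\Gamma_r)\cong\bigoplus_{\beta\in\mathcal B_r^i}k$ with the following properties.*
1. *For $s>r$, inflation to $\Gamma_s$ deletes the coordinates with $s|\mu|>\gamma$ and retains the others.*
2. *The class with coordinates $(c_\beta)$ maps to the class of $\pm\partial w$ in $H^i(A_r^\dagger)$, where $w$ is the formal series*
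$$w=\sum_{N\ge0}\Phi^N\Big(\sum_\beta c_\beta e_\beta\Big).$$

*Proof.* Let $E_r(F)$ be the total complex of $\Phi-1:A^\dagger_r\to A^\dagger_r$. Let $J\subset A_r^\dagger$ consist of the elements all of whose terms have $v_r>0$. An element of $J$ has $v_s\ge0$ for some $s<r$. So $\Phi-1$ is bijective on $J$, with inverse $-\sum_N\Phi^N$. We may therefore replace $A^\dagger_r$ by $A_r^\dagger/J$, and use (2.3.1).

In this quotient, the pairs $e_\beta,\partial e_\beta$ of which both members survive form an acyclic $\Phi$-stable summand. What remains is spanned by $1$ and by the $e_\beta$ with $v_r(e_\beta)\le0<v_r(\partial e_\beta)$. On the constants, $\Phi-1$ is surjective with kernel $\mathbb F_p$. On $\bigoplus_N k\,e_{\Phi^N\beta}$ it is injective, and $k\,e_\beta$ maps isomorphically to its cokernel. So $H^0(E_r(F))=\mathbb F_p$, and $H^i(E_r(F))$ has the description claimed for $H^i(\Gamma_r)$.

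If $i\ge2$, a source of level $0$ satisfies $|\mu'|\le|\mu|+p-1\le p|\mu|$. Hence
$$H^i(E_r(F))\to H^i(E_s(F))\ \text{ is zero for } i\ge2,\ s\ge pr.\tag{2.4.1}$$

Form $E_r(L)$ from $A_r^\dagger(L)$, and let $E=\varinjlim E_r(L)$, over the Galois extensions with $d(L)<r$. By 2.2, $R\Gamma(\Gamma_r,E)=E_r(F)$. It remains to show that $H^i(E)=0$ for $i\ge1$. Take a class in $H^i(E_r(K))$, where $d(K)<r$.

If $i=1$, the class is given by some $f\in K$ with pole order less than $\psi_K(r)$. It dies once we adjoin a root of $X^p-X=f$. The resulting field is fixed by $\mathcal I^r$.

If $i\ge2$, the class comes from $E_s(K)$ for some $s$ with $d(K)<s<r$. Choose $j=a/b<s$, with $a,b$ positive and prime to $p$, and a power $q$ of $p$ with $q\equiv1\pmod b$. Let $L_0$ be generated over $F$ by $t^{1/b}$ and a root of $X^q-X=t^{-j}$. This extension is Galois, $d(L_0)=j$, and
$$\psi_{L_0}(s)/[L_0:F]=s-j+j/q.$$
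The corresponding ratio for $L=KL_0$ is no larger, so it can be made arbitrarily small. Since $d(L)<s$, we have $\psi_L(r)=\psi_L(s)+[L:F](r-s)$. We may therefore arrange that $\psi_L(r)\ge p\,\psi_L(s)$. The class then dies in $E_r(L)$, by (2.4.1) for the field $L$. ∎

**Corollary.** *A class of degree at least $2$ on $\Gamma_r$ vanishes on $\Gamma_s$ if $s\ge pr$, or if $1/s\le1/r-1$. Consequently, a wildly ramified $\varphi$ satisfies*
$$\delta(\varphi)\le p^\nu d(\varphi),\qquad \frac1{\delta(\varphi)}\ge\frac1{d(\varphi)}-\nu .$$

*Proof.* The first condition is (2.4.1). For the second, a source in $\mathcal B_r^i$ has $\gamma\ge1$ in case (a) and $\gamma\ge p$ in case (b). So
$$|\mu|\ge|\mu'|-\gamma>\gamma(1/r-1)\ge\gamma/s.$$
Now start from any $r>d(\varphi)$. The least degree in which some class of $H^*(B)$ fails to lift is the degree of some $u_i$. By 1.3 Lemma, all classes of that degree lift after passing from $r$ to $s$. At most $\nu$ such steps are needed. ∎

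*Remark.* For $a\ge1$, the source $(1,x_a)$ contributes to $H^2(\Gamma_r)$ exactly when $1/(p^a+1)<r\le1/p^a$. The two ends of this interval are the two depths arising from [6].

## 3. Leading terms

In this section, $r>0$ is rational with denominator $m$, and $\Lambda=H^*(A_r)$. We have $\Lambda^0=k$. By 2.3, a class of positive degree is represented by a series $\sum c_\beta\,\partial e_\beta$, with $v_r(\partial e_\beta)$ bounded below on its support. The class is zero if and only if $v_r(e_\beta)$ is bounded below on that support.

**3.1.** We first record three properties of $\Lambda$.

**Lemma.**
1. *The map $H^*(A_r^+)\to\Lambda$ is surjective.*
2. *The map $\Phi-1$ is surjective on $\Lambda^i$ for $i\ge1$.*
3. *A $\Phi$-fixed class of positive degree that vanishes in $H^*(A_s)$ for all $s>r$ is zero.*

*Proof.* If $\beta$ has level $\lambda$, then $v_r(\partial e_\beta)\in p^\lambda m^{-1}\mathbb Z$. So the terms of negative valuation in a representing series have bounded level. On those terms $|\mu'|-|\mu|$ is bounded, and hence $v_r(e_\beta)$ is bounded below. They may be discarded, which proves (1).

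Let $f\in A_r^+$ be a series representing a class of positive degree. Then $-\sum_N\Phi^Nf$ converges coefficientwise in $A_r^+$, and $\Phi-1$ maps it to $f$. This proves (2).

In (3), let $f=\sum c_\beta\,\partial e_\beta$ represent the class. There is $C>0$ such that $v_r(e_\beta)\ge-C$ on the support of $\Phi f-f$. Take $\beta$ in the support of $f$ with $v_r(e_\beta)<0$. Then $v_s(e_\beta)<0$ for some $s>r$. Vanishing in $H^*(A_s)$ implies that there is a largest $N$ with $c_{\Phi^N\beta}\neq0$. The source $\Phi^{N+1}\beta$ lies in the support of $\Phi f-f$, so $p^{N+1}v_r(e_\beta)\ge-C$. Thus $v_r(e_\beta)\ge-C$ on the whole support of $f$. ∎

**3.2.** Fix a non-principal ultrafilter on $\mathbb N$. Let $\kappa$ be the corresponding ultrapower of $k$, which is an algebraically closed field. We now allow monomials $\mu$ with indices in $\mathbb Z$. Let $\tilde S$ be the graded ring whose elements of degree $i$ are arbitrary formal $\kappa$-linear combinations of monomials of cohomological degree $i$.

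Let $\mu\ne1$ have least index $\lambda$. Call $\mu$ *admissible* if
$$\epsilon_\lambda=0\ \text{ and }\ r|\mu|\in p^{\lambda+1}\mathbb Z,\qquad\text{or}\qquad \epsilon_\lambda=1\ \text{ and }\ r|\mu|\in p^\lambda\mathbb Z\smallsetminus p^{\lambda+1}\mathbb Z .$$
We also count $1$ as admissible. Admissibility is invariant under $\mu\mapsto\mu[1]$. For $\mu\neq1$ with non-negative indices, it says that $(r|\mu|,\mu)$ is a target. Note that
$$y_n^j\ \text{ is admissible if and only if }\ m\mid j.\tag{3.2.1}$$

For $f\in A_r^+$, put $\bar f=\sum_{r|I|=\gamma}c_{\gamma,I}z^I$. This defines a homomorphism of cosimplicial rings from $A_r^+$ to the cochains of the formal additive group. If $f$ is a cocycle, the class of $\bar f$ is a formal sum $\sum a_\mu\mu$. Define
$$\mathrm{lt}(f)=\sum_\mu\,(a_{\mu[N]})_{N}\ \mu\ \in\tilde S .$$
Here the sequence $(a_{\mu[N]})_N$ is defined for large $N$ and is viewed in $\kappa$.

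**Proposition.** *This construction gives a ring homomorphism $\mathrm{lt}:\Lambda\to\tilde S$ with the following properties.*
1. *Only admissible monomials occur in its image.*
2. *If $d(L)<r$, it extends to the corresponding homomorphism on $H^*(A_r(L))$.*
3. *Let $w+a$ be a cocycle of positive degree, with $w\in A_r^+$ and $a\in A_r^\dagger$. Its leading term is computed from the homogeneous components of $\bar w$ of large degree. In particular, $\mathrm{lt}$ kills the classes of positive degree coming from $A_r^\dagger$.*

*Proof.* The map is a ring homomorphism on $H^*(A_r^+)$. If $f=\sum c_\beta\,\partial e_\beta$, the class of $\bar f$ involves only the targets with $r|\mu'|=\gamma$. This gives (1). If $f$ is zero in $\Lambda$, those targets have bounded level. The level of $(r|\mu[N]|,\mu[N])$ tends to infinity with $N$, so $\mathrm{lt}(f)=0$. By 3.1 Lemma, the map descends to $\Lambda$.

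By 2.2 Lemma, the reductions over $F$ and over $L$ differ by a substitution $z\mapsto cz$, with $c\in k^\times$. We rescale the reduction over $L$ so that $c=1$. This gives (2).

In (3), only finitely many weights of $a$ contain a term with $v_r\le0$. The components of the cocycle in those weights are coboundaries, because each $C_\gamma$ is acyclic in positive degree. Removing them leaves a cocycle in $A_r^+$ whose reduction agrees with $\bar w$ in large degree. ∎

Call a monomial *pure* if it involves at most one index. Let $\mathrm{lt}_n$ be $\mathrm{lt}$ followed by projection on the monomials in $x_n,y_n$. It is a ring homomorphism and, by (3.2.1),
$$\mathrm{lt}_n(\Lambda^{\rm even})\subset\kappa[y_n^m].\tag{3.2.2}$$

**3.3.** The cohomology of a cosimplicial commutative $\mathbb F_p$-algebra carries natural Steenrod operations $P^i$ and $\beta P^i$, or $\mathrm{Sq}^i$ if $p=2$. They satisfy the Cartan formula, and the operation of degree zero is induced by $\Phi$ [15]. They commute with (2.2.1).

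Their action on $S$ ([22] §1) commutes with shifting indices. So they act on $\tilde S$, compatibly with $\mathrm{lt}$. There the operation of degree zero is the bijection $a\mu\mapsto a^p\mu[1]$. Composing with its inverse gives *normalized* operations, which are $\kappa$-linear and preserve $|\mu|$. They are as follows.

- For odd $p$, the total operation $\sum_i s^iP^i$ is the substitution $x_n\mapsto x_n$, $y_n\mapsto y_n+sy_{n-1}^p$. The operation $\beta P^0$ is the derivation $x_n\mapsto\pm y_{n-1}$, $y_n\mapsto0$.
- For $p=2$, the total operation is $x_n\mapsto x_n+sx_{n-1}^2$.

**Lemma.** *Let $\mathcal S\subset\tilde S$ be a graded subgroup stable under the Steenrod operations. If an inadmissible monomial occurs in some element of $\mathcal S$, then an inadmissible pure monomial occurs in some element of $\mathcal S$.*

*Proof.* Admissibility and purity are invariant under shifts, so we may use normalized operations. Let $\mu$ be inadmissible, with least index $\lambda$, and suppose it occurs in $\xi\in\mathcal S$.

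Consider the sums of monomials $\mu_1$ with $|\mu_1|=|\mu|$, modulo those involving an index less than $\lambda$. This is a finite-dimensional space on which the operations act, and the relevant component of $\xi$ is non-zero in it. Apply operations of positive degree for as long as the result is non-zero. We reach an element $\eta\ne0$ killed by all of them.

Let $p$ be odd. Then $\eta$ is fixed by the substitutions $1+s\Theta$, $s\in\kappa$, where $(\Theta y)_n=y_{n-1}^p$ for $n>\lambda$ and $(\Theta y)_\lambda=0$. We have $\Theta s=s^p\Theta$. A separable additive polynomial over $\kappa$ is a composite of ones of degree $p$. So these substitutions generate all those of the form $1+a_1\Theta+a_2\Theta^2+\cdots$. The latter act transitively on each affine space $y_\lambda=c\ne0$. Therefore $\eta$ involves no $y_n$ with $n>\lambda$.

The relation $\beta P^0\eta=0$ now reads $\sum_{n>\lambda}\pm y_{n-1}\,\partial\eta/\partial x_n=0$. It shows that $\eta$ involves no $x_n$ with $n>\lambda$. For $p=2$, the substitution argument applies directly to the $x_n$.

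So $\eta$ is a multiple of a pure monomial $\mu_0$ of index $\lambda$, with $|\mu_0|=|\mu|$. The exponent $\epsilon_\lambda$ is determined by $|\mu|$ modulo $p^{\lambda+1}$. Hence $\mu_0$ is inadmissible. ∎

**3.4.** At the last ramification jump, Chern classes have non-zero leading terms.

**Lemma.** *Let $G=\mathrm{Gal}(L/F)$, with $d(L)=r$. Let $V$ be a complex representation of $G$ that is non-trivial on $G^r$. Then $\mathrm{lt}_0(c_j(V))\ne0$ for some $j\ge1$.*

*Proof.* Let $K$ be the fixed field of $G^r$. Since $d(K)<r$, we may compute over $K$, by 3.2 Proposition. The group $G^r$ is elementary abelian. All its non-trivial characters have Swan conductor $a=\psi_K(r)$, an integer prime to $p$.

Such a character $\theta\in H^1(G^r)$ is given by an equation $X^p-X=f$, where $f\in K$ has a pole of order $a$. Under (2.2.1), $\theta$ maps to the class of $\pm\partial X=\mp\sum_N\Phi^N\partial f$. The reduction of $\partial f$ is a non-zero linear form, so every $x_n$ occurs in $\mathrm{lt}(\theta)$. The class $c_1(\theta)$ is the Bockstein of $\theta$. Hence $\mathrm{lt}_0(c_1(\theta))$ is a non-zero multiple of $y_0$.

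Let $j$ be the number of non-trivial characters in $V|_{G^r}$, counted with multiplicity. Then $c_j(V)$ restricts to the product of their first Chern classes, and the lemma follows. ∎

## 4. The integrality theorem

**4.1.** By 1.2 Lemma, Theorem A is a consequence of the following statement.

**Theorem.** *Let $\varphi$ be wildly ramified. Then $r=\delta(\varphi)$ is rational. Let $m$ be its denominator.*
1. *If $r=d(\varphi)$, then $m$ divides the degree of a relation in (1.2.1).*
2. *If $r>d(\varphi)$, then $m>1$ and $m$ divides some $D_i$.*

We prove this in 4.2–4.7. Let $L$ be the fixed field of $\mathrm{Ker}\,\varphi$, with Galois group $G$. The number $r$ is finite by 2.4 Corollary.

**4.2.** If $r=d(\varphi)$, it is rational. Suppose that $r>d(\varphi)$. By 1.3, $\varphi$ is not $r$-split. So there is a non-zero class $o\in H^i(\Gamma_r)$ that vanishes in $H^*_{\Gamma_r}(B)$. We have $i\ge2$, as $B$ is connected.

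For every $s>r$, the parameter is $s$-split, so $o$ vanishes on $\Gamma_s$. By 2.4 Proposition, every source $(\gamma,\mu)$ at which $o$ has a non-zero coordinate satisfies
$$r|\mu|=\gamma.\tag{4.2.1}$$
So $r$ is rational in this case too, and §3 applies.

**4.3.** Put $H=H^*(A_r(B))$. There is a spectral sequence $\Lambda\otimes_{\mathbb F_p}R\Rightarrow H$. We show that it degenerates.

**Proposition.** *Every element of $R$ lifts to $H$. Any homogeneous lifts of a homogeneous basis of $R$ form a basis of $H$ over $\Lambda$.*

*Proof.* We construct $\Phi$-fixed lifts by induction on the degree $q$. Suppose we have such lifts $\tilde b_j$ for a basis of $H^{<q}(B)$. They form a $\Lambda$-basis of the cohomology $H'$ of $(\tau_{<q}C(B)\otimes A_r(L))^G$, where $\tau_{<q}$ denotes truncation. They remain a basis, over $H^*(A_s)$, when $r$ is replaced by any $s>r$.

The obstruction to lifting $b\in H^q(B)$ is a $\Phi$-fixed element of $H'$ of degree $q+1$. Its coordinates are $\Phi$-fixed classes of positive degree in $\Lambda$. For $s>r$, the parameter is $s$-split, so $b$ lifts to $H^*(A_s(B))$ by (2.2.1). The coordinates therefore vanish in $H^*(A_s)$. By 3.1 Lemma (3) they are zero, and $b$ has a lift $\tilde b$.

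Now $\Phi\tilde b-\tilde b$ is a combination of the $\tilde b_j$ with coefficients of positive degree. By 3.1 Lemma (2), we can adjust $\tilde b$ to make it $\Phi$-fixed. The last assertion is the Leray–Hirsch theorem. ∎

**4.4.** Lift each $\tau_j$ to $H$ by its equivariant Chern class, and fix lifts of the $u_i$. These elements generate $H$ as a $\Lambda$-algebra.

Fix an index $n$, and write $y=y_n$ and $P=\kappa[y^m]$. By (3.2.2), we may form
$$\mathcal R=H^{\rm even}\otimes_{\Lambda^{\rm even},\,\mathrm{lt}_n}P .$$
This is a graded $P$-algebra, free of finite rank, with $\mathcal R/y^m\mathcal R=R\otimes\kappa$. By the graded Nakayama lemma,
$$\mathcal R=P[\tau,u]/(F_1,\dots,F_\ell,G_1,\dots,G_\nu),\tag{4.4.1}$$
where $F_j$ and $G_i$ are homogeneous lifts of $f_j$ and $u_i^{p^{e_i}}-g_i$. As $y$ has degree $1$, the constant term of a relation is zero unless $m$ divides its degree.

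**4.5.** We prove part (1) of the theorem. Suppose that $m$ divides no relation degree, and take $n=0$. By (4.4.1), there is a homomorphism of $P$-algebras $\mathcal R\to P$ killing all the $\tau_j$ and $u_i$.

Let $V$ be a faithful representation of $\hat G$. The equivariant bundle $B\times V$ is filtered by line bundles. So the image of $c_j(V)$ in $H$ lies in the ideal $(\tau)$, for every $j\ge1$. Applying the homomorphism gives $\mathrm{lt}_0(c_j(V))=0$ for all $j\ge1$. This contradicts 3.4 Lemma.

**4.6.** From now on $r>d(\varphi)=d(L)$. Forgetting the action of $G$ gives a ring homomorphism
$$H\longrightarrow R\otimes H^*(A_r(L)).\tag{4.6.1}$$
Evaluation at a point of $B$ is a map of cosimplicial rings $\mathrm{ev}:A_r(B)\to A_r(L)$. So
$$\mathcal S=\mathrm{lt}(\mathrm{ev}(H))\subset\tilde S$$
is stable under the Steenrod operations. Admissibility continues to refer to $F$ and $r$.

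**Lemma.** *An inadmissible monomial occurs in some element of $\mathcal S$.*

*Proof.* Take the class $o$ of 4.2, with coordinates $c_\beta$, and the series $w$ of 2.4 Proposition. By (4.2.1), $w$ lies in $A_r^+$. Since $o$ vanishes in $H^*_{\Gamma_r}(B)$, we have $\partial w=\partial a$ for some $a\in A_r^\dagger(B)$. Thus $w-a$ defines a class in $H$.

By 3.2 Proposition (3), applied over $L$, the leading term of $\mathrm{ev}(w-a)$ is computed from $\bar w$. The class of $\bar w$ is $\sum_{\beta,N}\pm c_\beta^{p^N}\mu[N]$. The monomials here are distinct, because the sources $\Phi^N\beta$ are distinct and all satisfy (4.2.1). So $\mu$ occurs in the leading term whenever $c_\beta\ne0$. As $(r|\mu|,\mu)$ is a source, $\mu$ is inadmissible. ∎

**4.7.** We now show that the failure of part (2) would exclude such monomials.

**Lemma.** *Suppose that $m=1$, or that $m$ divides none of the $D_i$. Then every pure monomial occurring in an element of $\mathcal S$ is admissible.*

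*Proof.* Fix $n$, with the notation of 4.4. The map $\mathrm{lt}_n\circ\mathrm{ev}$ induces a homomorphism of $P$-algebras $\varepsilon:\mathcal R\to\kappa[y]$. We claim that its image lies in $P$. This is trivial if $m=1$, so assume that $m$ divides no $D_i$.

Composing (4.6.1) with $\mathrm{lt}_n$ gives a homomorphism of graded $\kappa[y]$-algebras
$$\mathcal R\otimes_P\kappa[y]\longrightarrow R\otimes\kappa[y].\tag{4.7.1}$$
Both sides are free, and the map is the identity modulo $y$. It is therefore an isomorphism. It takes $\tau_j$ to $\tau_j\otimes1$, since $\tau_j$ comes from $H^*_G(B)$. Hence $\mathcal R/(\tau)$ becomes free of rank $\prod_ip^{e_i}$ after the faithfully flat extension $P\to\kappa[y]$.

On the other hand, $\mathcal R/(\tau)$ is a quotient of
$$P[u]\big/\big(G_1(0,u),\dots,G_\nu(0,u)\big).$$
This $P$-module is generated by $\prod_ip^{e_i}$ elements, because $G_i(0,u)\equiv u_i^{p^{e_i}}\pmod{y^m}$. So the two algebras are equal. By hypothesis, no $G_i$ has a constant term. Setting $\tau=u=0$ thus defines a homomorphism of $P$-algebras $\varepsilon':\mathcal R\to P$.

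The elements of positive degree in $R$ are nilpotent. By (4.7.1), there is therefore only one homomorphism of $P$-algebras $\mathcal R\to\kappa[y]$. So $\varepsilon=\varepsilon'$, and the claim follows.

Since $H$ is generated over $\Lambda$ by elements of even degree, $\mathrm{lt}_n(\mathrm{ev}(H))$ lies in the $P$-span of $\mathrm{lt}_n(\Lambda)$. Multiplication by $y_n^m$ preserves admissibility of monomials in $x_n,y_n$. The lemma follows from 3.2 Proposition (1). ∎

By 4.6 Lemma and 3.3 Lemma, an inadmissible pure monomial does occur in $\mathcal S$. So the hypothesis of the last lemma is false. This proves part (2) of 4.1 Theorem, and with it Theorem A. ∎

## 5. The special linear group

In this section $F$ is a local field, with residue field of $q$ elements and Weil group $\mathcal W_F$. We apply the preceding sections to its inertia group.

**5.1.** Let $\pi$ be an irreducible smooth representation of $\mathrm{SL}_n(F)$, with parameter $\varphi$ and depth $r$. If $F$ is $p$-adic, assume that $r<c_F$.

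**Theorem.** *We have $\delta(\varphi)=r$.*

We first express $r$ in Galois terms. Let $\tilde\pi$ be an irreducible representation of $\mathrm{GL}_n(F)$ containing $\pi$. Its components on $\mathrm{SL}_n(F)$ are conjugate, so all have depth $r$.

The Moy–Prasad groups of $\mathrm{SL}_n(F)$ are the kernels of the determinant on those of $\mathrm{GL}_n(F)$. On the vectors fixed by one of the former, the corresponding group of $\mathrm{GL}_n(F)$ therefore acts through characters of the form $\chi\circ\det$. So $r$ is the least depth of a twist of $\tilde\pi$.

The Langlands correspondence for $\mathrm{GL}_n$ preserves depth [3] and respects twisting. Hence $\varphi$ has a lift $\sigma:\mathcal W_F\to\mathrm{GL}_n(\mathbb C)$ with $d(\sigma)=r$, and no twist of $\sigma$ has smaller depth. The group $\mathrm{GL}_n$ has no torsion primes and has the same flag variety as $\mathrm{PGL}_n$. So $\delta(\varphi)\le r$.

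**5.2.** The reverse inequality rests on the next lemma.

**Lemma.** *If $\delta(\varphi)<r$, then $r$ is an integer.*

*Proof.* There is a finite quotient $G'$ of $\Gamma_r$, through which $\varphi$ factors, such that all of $H^*(B)$ lifts to $H^*_{G'}(B)$. Let $G$ be the image of $\mathcal I$ in $G'\times\mathrm{GL}_n(\mathbb C)$. Its last jump is $r$.

The Chern roots $\tau_1,\dots,\tau_n\in H^2_G(B)$ of $\sigma$ have differences coming from $H^2_{G'}(B)$. We may also write $\tau_1=\tau'+\zeta$, with $\tau'\in H^2_{G'}(B)$ and $\zeta\in H^2(G)$. Expand the elementary symmetric functions of the $\tau_i$ in a Leray–Hirsch basis that comes from $G'$ and contains $1$. The coefficient of $1$ shows that each $c_j(\sigma)$ is a polynomial in $\zeta$ with coefficients from $H^*(G')$.

By 3.2 Proposition (3), $\mathrm{lt}$ kills the classes of positive degree from $G'$. So 3.4 Lemma forces $\mathrm{lt}_0(\zeta)\ne0$. By (3.2.2), $m=1$. ∎

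**5.3.** Suppose that $\delta(\varphi)<r$. Then $d(\varphi)<r$, so $\sigma$ acts on $\mathcal I^r$ through a character $\theta$ of $\mathcal I^r/\mathcal I^{r+}$ that is fixed by $\mathcal W_F$.

Since $r$ is an integer, the norm maps realize the finite quotients of $\mathcal I^r/\mathcal I^{r+}$ as kernels of isogenies between additive groups over $\bar{\mathbb F}_q$ ([21] V §6). This embeds the character group, equivariantly, in $\mathrm{Ext}(\mathbb G_a,\mathbb Z/p)\cong\bar{\mathbb F}_q$. So at most $q$ characters are fixed by $\mathcal W_F$.

Class field theory supplies $q$ fixed characters, namely those of $U_F^r/U_F^{r+1}$, and each extends to $\mathcal W_F$. Hence $\theta$ extends to a character $\chi$ of $\mathcal W_F$. Then $d(\chi^{-1}\otimes\sigma)<r$, contrary to the choice of $\sigma$. This proves 5.1 Theorem, and so Theorem B. ∎

## 6. The least depth

Let $\hat G$ be almost simple, with Coxeter number $h$. The field $F$ may be any non-Archimedean local field.

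**6.1.** We prove Theorem C in this generality.

**Theorem.** *Let $\varphi$ be wildly ramified. Then $\delta(\varphi)\ge1/h$, with equality if and only if $d(\varphi)\le1/h$.*

We first note the application. In characteristic $p$, the parameter attached to a simple cuspidal representation in [12], [26] is the monodromy at infinity of the Bessel $F$-isocrystal. For every $p$, it is wildly ramified, and its depth is at most the formal slope $1/h$ of the underlying connection ([26] §4.5).

**Corollary.** *For that parameter, $\delta(\varphi)=1/h$, the depth of the simple cuspidal representation.*

**6.2.** The theorem concerns only the groups $\Gamma_r$ with $r\le1$. By 1.4, we may assume that $F$ has characteristic $p$. Since $h$ is the largest fundamental degree, Theorem A gives $\delta(\varphi)\ge1/h$. If equality holds, then $d(\varphi)\le1/h$.

It remains to show that $d(\varphi)\le1/h$ implies $\delta(\varphi)\le1/h$. We may assume that $\delta(\varphi)>d(\varphi)$. Then $\delta(\varphi)$ is a non-integral element of $D^{-1}\mathbb Z$, for a $p$-exceptional degree $D$. By 2.4 Corollary,
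$$1/\delta(\varphi)\ge h-\nu.\tag{6.2.1}$$

We use the tables of [14] and [19] §4. In types $A$ and $C$, one has $\nu\le1$ and $D\mid h$. The only non-integral positive multiple of $1/h$ satisfying (6.2.1) is $1/h$.

For the adjoint exceptional groups, the $p$-exceptional degrees are listed below, and $\nu$ is the length of each list. The lists for the simply connected groups are contained in these.

| type | $h$ | $p=2$ | $p=3$ | $p=5$ |
|---|---|---|---|---|
| $G_2$ | 6 | 6 | | |
| $F_4$ | 12 | 6 | 12 | |
| $E_6$ | 12 | 6 | 9, 12 | |
| $E_7$ | 18 | 2, 6, 10, 18 | 12 | |
| $E_8$ | 30 | 18, 20, 24, 30 | 12, 30 | 30 |

In each case, $h-\nu$ exceeds $h/2$ and exceeds every entry other than $h$. So (6.2.1) forces $\delta(\varphi)=1/h$.

**6.3.** There remain the groups isogenous to $\mathrm{SO}_N$, with $N\ge7$ and $p=2$. Here $h$ is even. The action on $B$ factors through the adjoint group, so we may assume that $\hat G$ is adjoint.

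We first lift $\varphi$ to a homomorphism $\varphi':\mathcal I\to\mathrm{SO}_N$ with $d(\varphi')\le1/h$. For odd $N$, there is nothing to do. For even $N$, we have $h=N-2$, and we choose $s$ with $1/(h-1)<s<2/N$. The obstruction to lifting is a class of degree $2$, and it vanishes on $\Gamma_s$ by 2.4 Corollary. So there is a lift $\varphi'$ with $d(\varphi')<2/N$. If $d(\varphi')>d(\varphi)$, the last ramification group of $\varphi'$ acts by $\pm1$. The Swan conductor of the standard representation is then the integer $N\,d(\varphi')$, so $d(\varphi')=1/N$. In either case, $d(\varphi')\le1/h$.

Conjugate $\varphi'$ into the compact group $\mathrm{SO}(N)$. By 2.4 Corollary, its Stiefel–Whitney classes $w_2,\dots,w_N$ vanish on $\Gamma_s$ for every $s>1/(h-1)$. The ring $H^*(\mathrm{SO}(N))$ has generators that transgress to these classes [5]. So the spectral sequence for $H^*_{\Gamma_s}(\mathrm{SO}(N))$ degenerates, and $H^*(\Gamma_s)$ injects into that ring. This map factors through $H^*_{\Gamma_s}(B)$. Hence $\varphi'$ is $s$-split, and $\delta(\varphi')\le1/(h-1)$.

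By Theorem A, either $\delta(\varphi')=d(\varphi')$, or the denominator of $\delta(\varphi')$ divides an even number $D\le h$. In both cases $\delta(\varphi')\le1/h$. Since $\delta(\varphi)\le\delta(\varphi')$, the proof of 6.1 Theorem is complete. ∎
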